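\documentclass[11pt]{article}
\usepackage{a4}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\SL}{\widetilde{\mathrm{SL}_2(\R)}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\mf}{\mathfrak}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title{The structure of isometries of compact Lorentzian manifolds}
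\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
In 1999, A.~Zeghib asked for the basic patterns from which every isometry of a compact Lorentzian manifold is built. We answer this question in all dimensions, for isometries of positive entropy if the metric is smooth and for all isometries if it is real-analytic. Up to finite covers and powers, there are two possibilities. Either the manifold is partitioned into finite quotients of nilmanifolds, which the isometry permutes equicontinuously by affine maps. Or the universal cover is diffeomorphic to $\SL\times N$, and the isometry differs by an equicontinuous factor from an element of the geodesic or horocycle flow along $\SL$. In the case of positive entropy, we determine the metric explicitly. The classification applies to every compact analytic Lorentzian manifold with non-compact isometry group.
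\end{abstract}

\setlength{\parindent}{0pt}
\setlength{\parskip}{1ex}

\section{Introduction}

The purpose of this paper is to describe the isometries of compact Lorentzian manifolds that preserve no Riemannian metric, together with the manifolds that carry them.

Adams and Stuck \cite{AS97} and Zeghib \cite{Ze98} determined the Lie algebras of the isometry groups of compact Lorentzian manifolds. If the algebra contains $\mf{sl}_2(\R)$ or a twisted Heisenberg algebra, the manifold is covered by a warped or twisted product. This is the basis of G\"unther's analysis of the homogeneous case \cite{Gu15}. For the other algebras, much less is known about the manifold, see \cite[Theorem~4]{Gu15}. The essential case is that of a single flow or a single isometry. It belongs to the program of D'Ambra and Gromov \cite{DG91}, and Zeghib \cite[Section~1]{Ze99a} asked explicitly for the fundamental patterns from which any Lorentz isometry can be built.

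In dimension three, the answer is due to Zeghib for flows \cite{Ze96} and to Frances in general \cite{Fr20}. The structure theorems we know of in higher dimensions need additional symmetry. They assume an analytic metric with non-elementary isometry group \cite{Ze99b}, a Heisenberg action of codimension one \cite{Me07}, a somewhere timelike Killing field \cite{PZ10}, a group of exponential growth \cite{Fr21}, or local symmetry \cite{Al26}. To a single isometry, Zeghib attached two Lipschitz foliations by lightlike hypersurfaces. He left open whether they can be different and still coincide somewhere \cite[after Theorem~1.1]{Ze99a}.

In Section~\ref{sec:basics}, we describe the model spaces, recall Zeghib's foliations, and prove the basic lemmas. One of them shows that the leaves of these foliations are always complete.

Our results are stated in Section~\ref{sec:main}. Theorem~\ref{th:main} says that there are only three patterns: affine maps of nilmanifolds, the geodesic flow, and the horocycle flow. It holds for smooth metrics if the entropy is positive. In the case of zero entropy we need the metric to be analytic, and we do not settle that case for smooth metrics.

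Section~\ref{sec:hyp} treats positive entropy. We show that the two foliations are smooth and everywhere transverse, and that the universal cover is a twisted product of a Riemannian manifold with the Heisenberg group or with $\SL$. The closest relative of this result is Ghys' classification of three-dimensional Anosov flows with smooth splitting \cite{Gh87}. Here, neither uniform hyperbolicity nor smoothness of a splitting is assumed.

Section~\ref{sec:par} treats zero entropy. As in \cite{Ze99b,Fr20,Fr21}, Gromov's theory provides Killing fields on the universal cover, and semisimple isotropy gives local warped products. An integral formula then shows that the relevant Killing fields either generate a solvable group or come from a horocycle flow. In both situations, a theorem of Auslander allows us to identify the isometry.

\section{Isometries of compact Lorentzian manifolds}\label{sec:basics}

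\subsection{Notations}

Let $M=(M,g)$ be a compact connected smooth Lorentzian manifold of dimension $n\ge2$ with fundamental group $\Gamma$. We freely pass to finite covers and subgroups of finite index. So $M$ is oriented and has a unit timelike vector field $T$, and isometries preserve orientation and time orientation. We put $T_h=h^*T$.

A subset of a Lie group is \emph{bounded modulo} a subgroup $J$ if it lies in $QJ$ for a compact set $Q$. Isometry groups act properly on frame bundles, so a sequence of isometries is bounded as soon as its $1$-jets along a bounded sequence of points are. An isometry is \emph{equicontinuous} if its powers are bounded.

For a closed non-compact subgroup $G\subseteq\Isom(M)$, let $\tG$ be the group of all lifts to the universal cover $\tM$. A sequence in $\tG$ is \emph{divergent} if its image tends to infinity in $G$. By Poincar\'e's theorem, almost every $x\in\tM$ is \emph{recurrent}, that is, $\delta_jx\to x$ for a divergent sequence $(\delta_j)$.

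The future unit timelike vectors at a point form a hyperbolic space, whose boundary consists of the null lines. Each such vector $t$ defines a norm $|v|_t^2=g(v,v)+2g(v,t)^2$. A \emph{null frame} consists of null vectors $Z,m$ with $g(Z,m)=1$ and an orthonormal basis of $\cS=\{Z,m\}^\perp$. The formula
\[t=\pm\eta^{-1}\big(m+\xi-\tfrac12(|\xi|^2+\eta^2)Z\big),\qquad \xi\in\cS,\ \eta>0,\]
gives half-space coordinates in which $\R Z=\infty$. We write $\langle\cdot,\cdot\rangle$ for the metric on spacelike vectors. For $\sigma\in\cS$, the infinitesimal \emph{null rotation} about $\R Z$ is $n_\sigma(v)=g(v,Z)\sigma-g(v,\sigma)Z$.

\subsection{Spaces appearing in the classification}\label{par:models}

For $\kappa\in\{0,1,-1\}$, let $S_\kappa$ be the simply connected Lie group with Lie algebra
\[[X_+,X_-]=D,\qquad [D,X_\pm]=\pm\kappa X_\pm.\]
Thus, $S_0$ is the Heisenberg group and $S_{\pm1}\cong\SL$.

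\begin{definition}
Let $N$ be a complete simply connected Riemannian manifold, $K$ a possibly trivial Killing field with flow $K^t$, and $W>0$ a $K$-invariant function. The \emph{hyperbolic model} $S_\kappa\times_DN$ is the quotient of $S_\kappa\times N$ by $(s\exp(tD),y)\sim(s,K^ty)$. Its tangent spaces are $\R X_+\oplus\R X_-\oplus TN$, with $X_\pm$ left-invariant. The metric extends that of $N$, the $X_\pm$ are null and orthogonal to $TN$, and $g(X_+,X_-)=W$.
\end{definition}

The group $S_\kappa$ acts isometrically from the left. So does the group $A$ of automorphisms $X_\pm\mapsto e^{\pm t}X_\pm$. Its conjugates are exactly the groups of boosts of $\R X_+\oplus\R X_-$ at the points of the model, and they generate $AS_\kappa$. Hence, every isometry preserving the line fields $\R X_\pm$ normalizes the actions of $AS_\kappa$ and of its commutator subgroup $S_\kappa$.

\begin{definition}
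A \emph{horocyclic model} is a product $\SL\times N$ with a metric
\begin{equation}\label{eq:horo}
g=W\,k+H\,\zeta^2+\zeta\cdot\omega+g_N.
\end{equation}
Here, $k$ is the Killing metric and $\zeta=k(Z,\cdot)$ for a left-invariant field $Z\ne0$ that is nilpotent in $\mf{sl}_2(\R)$. The functions $W>0$ and $H$, the one-form $\omega$, and the Riemannian metric $g_N$ are defined on $N$.
\end{definition}

These are exactly the Lorentzian metrics with Lorentzian fibers $\SL\times\{y\}$ that are invariant under left translations and under the flow of $Z$.

\subsection{Basic results}

A closed non-compact group $G\subseteq\Isom(M)$ is \emph{polarized} by a null line field $\ell$ if $T_h\to\ell$ uniformly as $h\to\infty$ in $G$. The following is \cite[Theorems~1.1, 1.2, 2.4, and~2.6]{Ze99a}, with the north-south dynamics expressed in terms of $T_h$.

\begin{theorem}[Zeghib]\label{th:zeghib}
If a null line field $\ell$ is a uniform limit of fields $T_h$, then $\ell$ is Lipschitz and $\ell^\perp$ is tangent to a foliation by totally geodesic hypersurfaces.

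If $f$ is not equicontinuous, then $T_{f^j}$ converges uniformly to $f$-invariant null line fields $\ell_\pm$ as $j\to\pm\infty$. The topological entropy of $f$ vanishes if and only if $\ell_+=\ell_-$.

A closed non-compact amenable subgroup of $\Isom(M)$ is polarized or contains an element of positive entropy.
\end{theorem}

For such an $\ell$ and a section $Z$ of it, we have almost everywhere
\begin{equation}\label{eq:gamma}
\nabla_vZ\equiv g(v,Z)\,\gamma\mod\ell,
\end{equation}
where $\gamma$ is a bounded section of $\ell^\perp/\ell$ that does not depend on $Z$.

The next lemma is in the spirit of Carri\`ere's completeness theorem for flat manifolds \cite{Ca89}, but needs no assumption on the curvature.

\begin{lemma}\label{lem:complete}
Let $\ell$ be as in Theorem~\ref{th:zeghib}. The leaves of $\ell^\perp$ are geodesically complete, and a Killing field of $\tM$ tangent to a leaf is complete along it. If a Killing field preserves $\ell$, the lifetime of its flow is constant along the leaves.
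\end{lemma}
\begin{proof}
Let $c:[0,1)\to M$ be a geodesic, or the projection of an integral curve, in a leaf. Transport a null frame with $Z\in\ell$ along $c$, by parallel transport or by the flow. In this frame, $\dot c$ and the derivative of the frame have constant components.

Let $(\xi,\eta)$ be the coordinates of $T_h$. We have $|\nabla_vT_h|_{T_h}\le C|v|_{T_h}$. Since $\dot c\perp Z$, also $|\dot c|_{T_h}\le C+C(1+|\xi|)/\eta$. The motion of the frame fixes $\infty$, so it acts on the half-space by an affine vector field. Therefore,
\[|\dot\xi|+|\dot\eta|\le C(1+|\xi|+\eta),\]
with $C$ independent of $h$. In particular, $(\xi,\eta)$ has a limit at time $1$.

If the limit of $\eta$ is positive for $T$, the frame stays in a compact set and $c$ extends. Otherwise all $T_h$ have the same limit as $T$, because each is at bounded hyperbolic distance from $T$. By Gronwall's inequality, the coordinates of $T_h(c(0))$ are then bounded independently of $h$. This contradicts the fact that they accumulate at $\infty$.

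Finally, suppose that a flow $\phi^t$ preserving $g$ and $\ell$ is defined at $x$. For $v\in\ell_x^\perp$, its orbit through $\exp v$ is $\exp(d\phi^tv)$, which exists by the first part.
\end{proof}

For a finite list $w$ of covariant tensors on Minkowski space, let $\partial w$ be the set of null lines that are limits of sequences $t_j$ with $|w|_{t_j}$ bounded.

\begin{lemma}\label{lem:tensor}
If $\R Z\in\partial w$, all components of $w$ with more entries $Z$ than $m$ vanish. If $\partial w$ spans a space $E$ of dimension at least two, the stabilizer of $w$ lies between $\mathrm{SO}^0(E)$ and $\mathrm{O}(E)\times\mathrm{O}(E^\perp)$. If $\partial w=\{\ell\}$, the stabilizer is a compact extension of a connected group of null rotations about $\ell$.
\end{lemma}
\begin{proof}
Along a hyperbolic geodesic, $|w|_t^2$ is a sum of exponentials with non-negative coefficients. So it is convex, and hence bounded on rays to points of $\partial w$. This gives the first claim. Consequently, $w$ is fixed by the boosts along any two lines of $\partial w$, and these generate $\mathrm{SO}^0(E)$. In the last case, the stabilizer is an algebraic group that fixes $\ell$ and contains no boosts.
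\end{proof}

We turn to two lemmas on Lie groups. Let $\tG$ be a discrete subgroup of a Lie group and $\Gamma\triangleleft\tG$ with $\tG/\Gamma\cong\mathbb{Z}$. Let $J$ be a connected solvable subgroup normalized by $\tG$. Put
\[L=\big(\overline{\tG J}\big)^0,\qquad\Delta=\tG\cap L.\]
Then $\Delta$ is normal in $\tG$, and $\Delta J$ is dense in $L$. By Auslander's theorem \cite[Theorem~8.24]{Ra72}, $L$ is solvable. That theorem only requires $\tG$ to be closed with solvable identity component. If $(\delta_j)$ is bounded modulo $J$, then $\delta_1^{-1}\delta_j\in\Delta$ after passing to a subsequence.

We also use Malcev's theorem: a discrete subgroup of a simply connected nilpotent group is cocompact in a unique connected subgroup, its \emph{hull} \cite[Chapter~II]{Ra72}.

\begin{lemma}\label{lem:hull}
$[\Delta,\Delta]\subseteq\Gamma$ is cocompact in a closed connected nilpotent subgroup $\cU\subseteq[L,L]$ that is normalized by $\tG$.
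\end{lemma}
\begin{proof}
Pass to the universal cover of $L$ and to the preimage of $\Delta$. Take the hull of its commutator subgroup in the nilpotent group $[L,L]$, and project back.
\end{proof}

If $\Gamma$ acts properly on a manifold, then so does $\Gamma\cU$, because $\Gamma$ is cocompact in it.

\begin{lemma}\label{lem:nil}
Suppose that $J$ is nilpotent. Then $\Delta\cap\Gamma$ and $\Delta$ are cocompact in closed connected nilpotent groups $\cN\triangleleft\cN'$ that are normalized by $\tG$. If a divergent sequence is bounded modulo a connected subgroup $V\subseteq J$, then $\cN'/\cN\cong\R$ and $\cN'=\cN\,(\cN'\cap V)$.
\end{lemma}
\begin{proof}
Again, we may assume that $L$ is simply connected. Its roots are trivial on $J$. For $\delta\in\Delta$, the characteristic polynomial of $\Ad\delta$ on the Lie algebra $\mf u$ of $\cU$ has integer coefficients. Its zeros are values of roots, so it extends continuously to $L/J$. By density, it is constant. Hence, $\Delta$ acts unipotently on $\mf u$, and $\Delta$ and $L/J$ are nilpotent.

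Decompose the complexified Lie algebra of $L$ into generalized weight spaces of $\Delta$. Let $C$ be the connected subgroup belonging to the trivial weight. Then $L=CJ$, and a root is trivial on $\Delta$, or on $C$, only if it is trivial. So the Lie algebra $\mf c$ of $C$ is nilpotent and self-normalizing. Its normalizer in $J$ is connected, since $J$ acts unipotently. Thus, the normalizer of $\mf c$ in $L$ is $C$, and $\Delta\subseteq C$. Let $\cN$ and $\cN'$ be the hulls in $C$.

In the situation of the last claim, we may take the divergent sequence $\delta_j$ in $\Delta$. So $\Delta/(\Delta\cap\Gamma)\cong\mathbb{Z}$ and $\cN'/\cN\cong\R$. Let $\delta_jv_j$ be bounded, $v_j\in V$. The connected subgroup $\cN'J$ is closed, so $\delta_j=k_jw_j$ with $k_j\in\cN'$ bounded and $w_j$ in the connected group $\cN'\cap J$. In the nilpotent group $J$, the product $(\cN'\cap J)V$ is closed. So $w_j$ is bounded modulo $\cN'\cap V$. As $\delta_j$ is unbounded modulo $\cN$, the connected group $\cN'\cap V$ maps onto $\cN'/\cN$.
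\end{proof}

\section{Main theorems}\label{sec:main}

Let $f$ be an isometry that is not equicontinuous, and let $G=\langle f\rangle$.

\begin{definition}
We say that $f$ is of \emph{nil type} if $\tG$ normalizes a closed connected nilpotent group $\cN\subseteq\Isom(\tM)$ such that $\Gamma\cap\cN$ is cocompact in $\cN$ and $f$ acts equicontinuously on $\Gamma\cN\backslash\tM$.

We say that $f$ is of \emph{geodesic} or \emph{horocyclic type} if the following hold:
\begin{enumerate}
\item $\tM=\SL\times N_0$ as a manifold. The left action of $\SL$ is isometric, has Lorentzian orbits, and is normalized by $\tG$.
\item Right multiplication by a hyperbolic or unipotent one-parameter group, respectively, descends to an isometric flow $\phi^t$ on $M$.
\item $f=\phi^t\circ h$ for some $t\ne0$ and an equicontinuous isometry $h$ commuting with the flow.
\end{enumerate}
\end{definition}

For nil type, the $\cN$-orbits partition $M$ into compact submanifolds that are finitely covered by nilmanifolds, and $f$ permutes them by affine maps.

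\begin{theorem}\label{th:main}
Let $f$ be an isometry of a compact smooth Lorentzian manifold $M$ that is not equicontinuous. Suppose that $f$ has positive entropy or that $M$ is real-analytic. Then, after passing to a finite cover and a power, $f$ is of nil type, of geodesic type, or of horocyclic type.
\end{theorem}

This is a consequence of the following two theorems, which are also understood up to finite covers and powers.

\begin{theorem}\label{th:hyp}
Let $M$ be smooth and let $f$ have positive entropy. Then $\tM$ is a hyperbolic model $S_\kappa\times_DN$ with $\ell_\pm=\R X_\pm$. In particular, $\ell_+$ and $\ell_-$ are smooth and everywhere different, and $f$ is partially hyperbolic with isometric center.
\begin{enumerate}
\item If $\kappa\ne0$, then $f$ is of geodesic type.
\item If $\kappa=0$, then $f$ is of nil type, and $\cN$ contains the image of $S_0$.
\end{enumerate}
\end{theorem}

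\begin{theorem}\label{th:par}
Let $M$ be real-analytic, and let $f$ have zero entropy without being equicontinuous. Then one of the following holds:
\begin{enumerate}
\item $f$ is of horocyclic type, and $\tM$ is a horocyclic model.
\item $f$ is of nil type and preserves the image of every $\cN$-orbit. Moreover, $\cN$ and a lift of $f$ generate a nilpotent group.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:all}
Every compact real-analytic Lorentzian manifold with non-compact isometry group has a finite cover with an isometry of one of the three types.
\end{corollary}

\begin{remark}
All four cases occur. Examples are the geodesic and horocycle flows on compact quotients of $\mathrm{SL}_2(\R)$, and hyperbolic and unipotent automorphisms of flat Lorentzian tori. Applied to time-one maps, the theorems also describe Killing fields.
\end{remark}

\section{Isometries of positive entropy}\label{sec:hyp}

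Let $\Omega$ be a component of the non-empty open set $\{\ell_+\ne\ell_-\}$. As the volume is finite, we may assume $f(\Omega)=\Omega$. Since the leaves are totally geodesic, $\Omega$ is a union of leaves of either foliation. On $\Omega$, put $E=\ell_+\oplus\ell_-$ and $C=E^\perp$. The bundle $C\cong\ell_\pm^\perp/\ell_\pm$ is tangent to a totally geodesic foliation. Its leaves are complete Riemannian manifolds by Lemma~\ref{lem:complete}. Equation~\eqref{eq:gamma} defines bounded $f$-invariant sections $\gamma_\pm$ of $C$.

\subsection{Local structure}

\begin{lemma}\label{lem:smooth}
The fields $\ell_\pm$ are smooth on $\Omega$. Continuous $f$-invariant functions on $\Omega$ are constant along $\ell_\pm$, and continuous $f$-invariant sections of $C$ are parallel along $\ell_\pm$.
\end{lemma}
\begin{proof}
We use Hopf's argument. Let $\Pi^t$ be the bounded operator on $L^2(\Omega,\ell_+^\perp/\ell_+)$ given by parallel transport along the flow of a $T$-unit section of $\ell_+$.

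If $x$ and $f^jx$ stay in a compact subset of $\Omega$ and $j\to+\infty$, then $\|df^j_x|_{\ell_+}\|\to0$, because $T_{f^j}\to\ell_+$. Hence, for a continuous section $\varphi$ over $M$, the bounded sequence $(\Pi^t-1)f^{j*}\varphi$ tends to zero in measure on $\Omega$. By the mean ergodic theorem, $\Pi^t$ fixes every invariant $L^2$-section. The same applies to functions and to $\ell_-$.

Along a geodesic tangent to $\ell_+$, take a parallel null frame and let $\xi$ be the boundary coordinate of $\ell_-$. Then $\dot\xi=\gamma_-$. So $\xi$ is affine on almost every such geodesic, and by continuity on all of them. Thus, $\ell_-$ is smooth along smooth curves transverse to $\ell_-^\perp$. Exponentiating $\ell_-^\perp$ along such a curve gives a smooth foliation chart. The argument for $\ell_+$ is the same.
\end{proof}

Choose sections $Z_\pm$ of $\ell_\pm$ with $g(Z_+,Z_-)=1$ and dual forms $\zeta_\pm=g(Z_\pm,\cdot)$. We also regard $\gamma_\pm$ as one-forms. There is a one-form $\alpha$ such that
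\[\nabla Z_\pm=\pm\alpha\otimes Z_\pm+\zeta_\pm\otimes\gamma_\pm,\qquad d\zeta_\pm=(\pm\alpha-\gamma_\pm)\wedge\zeta_\pm.\]
The two-forms $\omega_\pm=d(\pm\alpha-\gamma_\pm)$ are $f$-invariant. By recurrence, they are invariant under the boosts of $E$. Since $\omega_\pm\wedge\zeta_\pm=0$, it follows that $\omega_\pm=k_\pm\,\zeta_+\wedge\zeta_-$.

Put $\mu=\gamma_++\gamma_-$. Then $d\omega_\pm=0$ and Lemma~\ref{lem:smooth} give $dk_\pm=k_\pm\mu$. If one of the $k_\pm$ is not identically zero, it has no zeros and $\mu$ is exact. Otherwise, $d\mu=-\omega_+-\omega_-=0$. In both cases, $k_-=-k_+$, and on $\widetilde\Omega$ we can write
\[\mu=-d\log W,\qquad k_+=\kappa/W\quad\text{with }\kappa\in\{0,\pm1\}.\]
The forms $\bar\zeta_\pm=W^{-1/2}\zeta_\pm$ and $\bar\alpha=\alpha-\frac12(\gamma_+-\gamma_-)$ satisfy
\begin{equation}\label{eq:MC}
d\bar\zeta_\pm=\pm\bar\alpha\wedge\bar\zeta_\pm,\qquad d\bar\alpha=\kappa\,\bar\zeta_+\wedge\bar\zeta_-.
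\end{equation}

\begin{proposition}
$\widetilde\Omega$ is a hyperbolic model $S_\kappa\times_DN$, where $N$ is the universal cover of a leaf of $C$ and $K=W(\gamma_--\gamma_+)$.
\end{proposition}
\begin{proof}
Let $\pi:P\to\widetilde\Omega$ be the bundle of pairs $(Z_+,Z_-)$ with $Z_+$ future directed. The forms in \eqref{eq:MC} are globally defined on $P$, and their common kernel $\widehat C$ is a foliation lifting $C$. Let $X_\pm$ be the lift of $W^{1/2}Z_\pm$ to $\ker\bar\alpha$, and put $D=[X_+,X_-]$. Then $D$ projects to $K$ and $\bar\alpha(D)=\kappa$.

By Lemma~\ref{lem:smooth}, $[K,Z_\pm]$ has no $C$-component. Together with \eqref{eq:MC}, this gives $[D,X_\pm]=\pm\kappa X_\pm$. It also shows that the lift of $K$ to $\widehat C$ commutes with $X_\pm$. The integral curves of $X_\pm$ project to geodesics tangent to $\ell_\pm$, so they are complete. Hence, $S_\kappa$ acts on $P$ from the right.

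This action preserves $\widehat C$ and $W$. It preserves the metric on $\widehat C$, because $\nabla_vZ_\pm\in\ell_\pm$ for $v\in C$. So $K$ is a Killing field of $N$ preserving $W$. Regard $N$ as the universal cover of a leaf of $\widehat C$. Then $(s,y)\mapsto\pi(y\cdot s)$ induces a local isometry $S_\kappa\times_DN\to\widetilde\Omega$.

It remains to lift paths. Lift a path of $\widetilde\Omega$ to a path $c$ in $P$ tangent to $\ker\bar\alpha$. Let $s^{-1}\dot s$ be the component of $\dot c$ along $X_\pm$. Then $c\cdot s^{-1}$ is tangent to $\widehat C$, so it lifts to $N$. Thus, our local isometry is a covering.
\end{proof}

\subsection{The case \texorpdfstring{$\kappa\ne0$}{of non-zero kappa}}

We first show $\Omega=M$. We have
\[g(R(\cdot,\cdot)Z_+,Z_-)=d\alpha+\langle\gamma_+,\gamma_-\rangle\,\zeta_+\wedge\zeta_-,\qquad d\gamma_+(Z_+,Z_-)=\langle\gamma_+,\gamma_+-\gamma_-\rangle.\]
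The norms $|R|_{T_{f^j}}$ are uniformly bounded. By convexity, the same bound holds for $|R|_t$ with $t\in E$. So $k_+=\kappa/W$ is bounded on $\Omega$, that is, $W\ge c>0$.

The geodesics of the model are projections of trajectories of the Hamiltonian
\[P_+P_-/W+\tfrac12|p|^2\]
on $T^*S_\kappa\times T^*N$, where $P_\pm,P_D$ are the left-invariant momenta. Both $P_D$ and $P_+P_-$ are conserved. Hence, $|p|$ is bounded and $|\dot P_\pm|\le C|P_\pm|$. Therefore, $\Omega$ is geodesically complete, and $\Omega=M$.

The function $W=\kappa/k_+$ is defined on $M$. So $K$ is a Killing field on $M$ commuting with $f$. On the group of isometries preserving $\ell_+$ and $\ell_-$, consider the homomorphism
\[\chi(h)=\int_M\log\|dh|_{\ell_+}\|.\]
Choose $Z_\pm$ globally on $M$, and write $X_\pm=W^{1/2}Z_\pm$ and $a_\pm=\bar\alpha(X_\pm)$. Then $\dv X_\pm=\pm a_\pm$ and $[X_+,X_-]=K-a_+X_--a_-X_+$. So \eqref{eq:MC} gives
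\[\dv(a_-X_+-a_+X_-)=\bar\alpha(K)-\kappa.\]
The Lie derivative of $\bar\zeta_+$ along $K$ is $\bar\alpha(K)\bar\zeta_+$. Thus, $\chi$ is non-trivial on the flow of $K$, and we can choose $t$ such that $h=K^{-t}f$ has $\chi(h)=0$. Every power of $h$ then has norm one on $\ell_+$ at some point. So $h$ is equicontinuous.

Finally, the isometric flow $K^t$ on $N$ is unbounded, since it is unbounded on $M$. Hence it is proper, $N\cong\R\times N_0$, and $\tM\cong S_\kappa\times N_0$. This proves Theorem~\ref{th:hyp} for $\kappa\ne0$.

\subsection{The case \texorpdfstring{$\kappa=0$}{of zero kappa}}

Until we know that $\Omega=M$, let $\Gamma=\pi_1(\Omega)$ and let $\tG$ act on $\widetilde\Omega$. We apply Lemma~\ref{lem:hull} with $J=AS_0$.

\begin{lemma}
$\cU$ contains the image of $S_0$.
\end{lemma}
\begin{proof}
Each $\delta\in\tG$ acts on the null coordinates $u_\pm$ of $S_0/\exp(\R D)=\R^2$ by affine maps with ratios $\lambda_\pm(\delta)$. Let $\delta_jx\to x$ with $(\delta_j)$ divergent. Then $\delta_j$ is bounded modulo the boosts at $x$. So $\log(\lambda_+\lambda_-)(\delta_j)$ is bounded, whereas $\log\lambda_\pm(\delta_j)$ is not.

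For large $j$, put $\delta=\delta_1^{-1}\delta_j\in\Delta$. The numbers $\lambda_\pm(\delta)$ are eigenvalues of $\Ad\delta$ with eigenvectors in $X_\pm+\R D$. The other eigenvalues stay in a compact subset of $\mathbb{C}^*$, because $\delta$ is bounded modulo $J$. In particular, $\lambda_\pm(\delta)$ are simple.

Suppose that $\Delta$ acts commutatively on the $u_+$-line. Then it has exactly one fixed point, which is fixed by $\tG$. For a recurrent point $x$ not lying over it, $\log\lambda_+(\delta_j)$ would be bounded, a contradiction.

So $\mf u$ maps equivariantly onto the translations of the $u_+$-line, and it contains the eigenvector for $\lambda_+(\delta)$. The same holds for $\lambda_-(\delta)$. These two vectors generate the Lie algebra of $S_0$.
\end{proof}

The projection $\Omega\to B=\Gamma\cU\backslash\widetilde\Omega$ is proper. Measuring only the $C$-component of paths defines an $f$-invariant metric on $B$. Its closed balls are compact, since they are images of balls of $N$. As $f$ has recurrent points, it generates a bounded subgroup of $\Isom(B)$.

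Choose a $\Gamma\cU$-invariant unit timelike section of $E$, and use it to define $\varphi_j=\log\|df^j|_{\ell_-}\|$ and $\alpha$. Then $\varphi_j$ is constant along $\cU$-orbits, and $d\varphi_j=\pm(f^{j*}\alpha-\alpha)$. The images under $f^j$ of a path tangent to $C$ have constant length and stay in a compact subset of $\Omega$. So $\varphi_j(x)-\varphi_j(x_0)$ is bounded, uniformly in $j$ and for $x$ in compact sets.

Consequently, $\varphi_{i+j}(x_0)=\varphi_i(x_0)+\varphi_j(x_0)+O(1)$. There is thus a constant $\chi$ with
\[\varphi_j(x)=j\chi+O(1)\qquad\text{for every }x\in\Omega,\]
and $\chi>0$ because $T_{f^j}\to\ell_+$.

Suppose $\Omega\ne M$. Then $B$ is unbounded, and entire orbits of $f$ lie in arbitrarily small neighborhoods of $\partial\Omega$. Since $\ell_-$ is continuous on $M$, a limit of invariant measures on their closures is an invariant measure on $\partial\Omega$ for which $\ell_-$ has mean exponent $\chi$. By Oseledets' theorem, some point of $\partial\Omega$ has a contracted null line different from $\ell_-$. This line is the limit of $T_{f^j}$, so it is $\ell_+$. But $\ell_+=\ell_-$ on $\partial\Omega$.

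Hence $\Omega=M$, and $f$ is of nil type with $\cN=\cU$. This completes the proof of Theorem~\ref{th:hyp}.

\section{Isometries of zero entropy}\label{sec:par}

Let $M$ be analytic and let $G$ be polarized by $\ell$. We assume $G=\langle f\rangle$ only in Paragraph~\ref{par:end}. Unless stated otherwise, leaves are those of $\ell^\perp$ in $\tM$. We use that a non-trivial Killing field which is null everywhere has no zeros \cite[Lemma~6.1]{AS97}.

\subsection{Isotropy}

\begin{lemma}\label{lem:transversal}
There is no $G$-invariant measurable line field transverse to $\ell^\perp$ on an invariant set of positive measure.
\end{lemma}
\begin{proof}
Together with $\ell$, such a field spans a plane containing a second null line $\R m$. Choose $h_j\to\infty$ and $x$ such that $x$ and all $h_jx$ lie in a set on which $m$ is uniformly transverse to $\ell^\perp$. In the null frames, $dh_j$ is a rotation times an unbounded boost. So one of $T_{h_j}(x)$ and $T_{h_j^{-1}}(h_jx)$ is close to $\R m$. This contradicts polarization.
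\end{proof}

Let $\mf k$ be the algebra of all Killing fields of $\tM$. Local Killing fields extend to $\tM$ \cite{No60}. By Gromov's Frobenius theorem \cite{Gr88}, there is $r$ such that, for all $x$, the isotropy algebra $\mf k_x$ is the Lie algebra of the stabilizer $I_x$ of
\[w_x=(R,\nabla R,\dots,\nabla^rR)_x.\]
We have $\ell_x\in\partial w_x$. Orbits of algebraic groups are locally closed. So, in a local frame,
\begin{equation}\label{eq:return}
\delta_j\in\Isom(\tM),\ \delta_jx\to x\quad\Longrightarrow\quad d\delta_j(x)\in\varepsilon_jI_x\ \text{ with }\varepsilon_j\to\mathrm{id}.
\end{equation}

Call $x$ \emph{generic} if $\dim\mf k_x$ is minimal and, subject to this, the trace form on $\mf k_x$ has maximal rank. The non-generic points lie in a proper analytic subset. By Lemma~\ref{lem:tensor}, there are two possibilities.

In the \emph{unipotent case}, the trace form has a kernel $V_x\ne0$ at generic points. It consists of null rotations about $\ell_x$, and $I_x/\exp V_x$ is compact. Then all Killing fields preserve $\ell$. By Cramer's rule, near any point $\ell$ is spanned on a dense open set by an analytic vector field. So a Killing field that is orthogonal or tangent to $\ell$ on an open set is so everywhere.

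Otherwise, the trace form is non-degenerate at generic points. By \eqref{eq:return} and Lemma~\ref{lem:transversal}, the span $E_x$ of $\partial w_x$ then has dimension at least three almost everywhere. We treat this case first.

\subsection{Leaves of constant curvature}\label{par:const}

The space $E_x$ is a semialgebraic function of $w_x$, so it is analytic on a dense open set. Choose an open part of this set on which its dimension $d+1\ge3$ is maximal.

We recall the argument for warped products from \cite{Ze99b}. The tensor $\nabla E$ is $\mathrm{SO}^0(E)$-invariant, so $\nabla_vX\equiv g(v,X)\nu$ modulo $E$ for sections $X$ of $E$. For the same reason, the normal field $\nu$ is parallel along $E$. Hence, $g$ is locally a warped product whose fibers are tangent to $E$ and have constant curvature. The Killing fields of the fiber form a subalgebra $\mf e\subseteq\mf k$. The line $\ell$ lies in $E$ and is parallel along $E^\perp$.

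By Lemma~\ref{lem:complete}, the leaves of $\ell^\perp\cap E$ cover entire lightlike hyperplanes of the model fiber. These hyperplanes form a Lipschitz family. Its normal derivative, which exists almost everywhere, is a function $\psi$ on the hyperplane. It has no zeros, because the holonomy of the foliation is bi-Lipschitz. For positive curvature, $\psi$ would be a linear function on a sphere, which is impossible.

\subsubsection{Flat fibers}

Here $\psi$ is affine, hence constant. So $\ell$ is parallel in the fibers.

Let $\mf t\cong\R^{1,d}$ be the translations in $\mf e$. By analyticity, their Gram form on all of $\tM$ is $W$ times the Minkowski form, and $W\ge0$ because $d\ge2$. The above description holds wherever $W>0$. By the maximality of $d$, the algebra $\mf e$ is generated by the non-compact simple ideals of the generic isotropy algebras. So it is normalized by $\tG$. On each component of $\{W>0\}$, the line $\ell$ is spanned by a null vector of $\mf t$.

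\begin{lemma}
One null vector $Z\in\mf t$ spans $\ell$ on all of $\tM$.
\end{lemma}
\begin{proof}
On $\ell^\perp$, the form $d\log W=-2\langle\gamma,\cdot\rangle$ is bounded. So the analytic set $\{W=0\}$ is a locally finite union of leaves, each with compact image in $M$. Let $\cL$ be one of them.

At $x\in\cL$, all elements of $\mf t$ are proportional. Those that vanish at $x$ form a hyperplane without null vectors, and its normal is a point of the hyperbolic space $\mathbb H^d\subset\mf t$. The resulting map $\cL\to\mathbb H^d$ is onto, because $\mf e$ preserves $W$ and is therefore complete along $\cL$.

If the two sides of $\cL$ gave different null lines, the stabilizer of $\cL$ in $\Gamma$ would preserve a geodesic of $\mathbb H^d$. The distance to this geodesic would be an unbounded continuous function on a compact leaf.
\end{proof}

An element $\delta\in\tG$ acts on $\mf t$ by a similarity of ratio $\rho(\delta)$. Write $\rho(\delta)\chi(\delta)$ for its eigenvalue on $Z$. Its eigenvalue on $\mf t/Z^\perp$ is then $\rho(\delta)/\chi(\delta)$.

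Let $W(x)>0$, and let $V_x\subset\mf e$ be the null rotations about $\ell_x$. If $\delta_jx\to x$, then $\rho(\delta_j)\to1$. If moreover $\log\chi(\delta_j)$ is bounded, then $\delta_j$ is bounded modulo $\exp V_x$. The Heisenberg algebra $V_x\oplus Z^\perp$ does not depend on $x$. It is tangent to the leaves, hence complete.

Suppose that some element of $\mf t$ is incomplete. By Lemma~\ref{lem:complete}, its lifetime in one time direction is finite and continuous on a non-empty open subset of $\{W>0\}$. Since $\delta$ rescales the lifetime by $\rho/\chi$, we get $\chi(\delta_j)\to1$ for returns in this set. So the following holds.

\begin{itemize}
\item[(A)] $\tG$ normalizes a connected nilpotent group $J\subseteq\Isom(\tM)$. For almost every $x$ in a non-empty open set, some divergent sequence is bounded modulo a connected subgroup of $J$ fixing $x$.
\end{itemize}

If instead $\mf t$ is complete, then so is $\mf e$, and we obtain:

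\begin{itemize}
\item[(A$'$)] The translations, together with the null rotations and boosts in $\mf e$ preserving $\R Z$, generate a solvable group $J$ normalized by $\tG$. If $W(x)>0$ and $\delta_jx\to x$, then $(\delta_j)$ is bounded modulo $J$.
\end{itemize}

\subsubsection{Anti-de Sitter fibers}

Now $\mf e=\mf{so}(2,d)$.

\begin{lemma}
The local warped product structure exists on all of $\tM$, and $\ell$ is spanned by an element of $\mf e$.
\end{lemma}
\begin{proof}
The set of points whose $\mf e$-orbit is locally anti-de Sitter of dimension $d+1$ is open. On it, $g(X,X)=\langle XP,XP\rangle$ for all $X\in\mf e$, with $P\in\R^{2,d}$ timelike. At a boundary point, the same formula holds with $P$ timelike, null, or zero.

If $P\ne0$, this form is indefinite, so its kernel is the isotropy algebra. For timelike $P$, the point therefore belongs to our set. For null $P$, the isotropy contains a parabolic subalgebra. It also does for $P=0$, since then the orbit has dimension at most one. But a parabolic subalgebra of $\mf{so}(2,d)$ has real rank two and does not embed in $\mf{so}(1,n-1)$. This proves the first claim. As before, $\tG$ normalizes $\mf e$.

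Consider the universal cover of the fiber through $x$. Its lightlike leaves develop onto entire hyperplanes $e^\perp$, so their leaf space is Hausdorff, hence an interval $I$. Since $\psi=\langle\dot e,\cdot\rangle$ has no zeros, $\dot e$ is causal. In coordinates with $x=(0,1,0)$, we can therefore write
\[e(t)=(\cos t,\sin t,y(t)),\qquad t\in I,\]
where $y$ is a $1$-Lipschitz curve in the unit sphere and $\ell_x=\R e(0)$.

Put $t_+=\min(\pi,\sup I)$. This is the first return to $x^\perp$ or the end of $I$. So the projection of $\R e(t_+)$ to $x^\perp=E_x$ is an invariant measurable line field. By Lemma~\ref{lem:transversal}, for almost every $x$ we have $\langle y(t_+),y(0)\rangle=\cos t_+$. Then $y$ is a unit speed great circle on $[0,t_+]$.

Varying $x$, we see that on almost every fiber the curve $e$ lies in one isotropic plane $\R e_1\oplus\R e_2$. The Killing field $e_1\wedge e_2$ spans $\ell$ there. As $\ell$ is parallel along $E^\perp$, the plane is locally constant, hence constant.
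\end{proof}

The null rotations $e(0)\wedge\sigma$ at $x$ preserve this plane. Those with $\langle\sigma,\dot e(0)\rangle\ne0$ move the leaves.

\subsection{An integral formula}

We now treat the unipotent and the anti-de Sitter case together. Let $\mf h\subseteq\mf k$ consist of the fields preserving $\ell$, and let $\mf h_0$ be the ideal of those tangent to all leaves.

Let $\cL$ be a leaf near which $\ell$ is analytic, and let $\mf b_\cL\subseteq\mf h$ consist of the fields tangent to $\cL$. Such a field induces a Killing field on the Riemannian local quotient $\cL/\ell$ and a vector field on the local leaf space. Let $\mf q_\cL$ be the ideal of $\mf b_\cL$ for which the former vanishes and the latter has zero derivative at $\cL$. Then $[\mf q_\cL,\mf h]\subseteq\mf b_\cL$.

Along $\cL$, the elements of $\mf q_\cL$ are tangent to $\ell$ and parallel in the direction of $\ell$. So $\mf q_\cL$ is abelian. Its elements vanishing at $x\in\cL$ form the space $V_x$ of all null rotations about $\ell_x$ in $\mf h$. Generically, $V_x\ne0$.

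Suppose that $V_x\subseteq\mf h_0$ on an open set. This only happens in the unipotent case. Then $V_x$ lies in the abelian ideal $\mf q_\cL\cap\mf h_0$ of $\mf h_0$, hence in the nilradical of $\mf h_0$. The nilradical is complete by Lemma~\ref{lem:complete}, so \eqref{eq:return} gives (A).

We assume the contrary from now on. Let $\Omega$ be the dense open union of the leaves to which $\mf h$ is transverse. There, $\ell$ is analytic and $\dim\mf q_\cL$ is locally constant. If $F\in\mf h$ is transverse and $0\ne X\in V_x$, then $[X,[X,F]]$ lies in $\mf q_\cL$ and does not vanish at $x$. Hence $k=\dim V_x=\dim\mf q_\cL-1$ is locally constant, and $V_x\not\subseteq\mf h_0$ on all of $\Omega$.

By Lie's classification of transitive algebras on the line, $\mf h/\mf h_0\cong\mf{sl}_2(\R)$ acts by $\partial_u,u\partial_u,u^2\partial_u$ in a suitable transverse coordinate $u$. Evaluating $du(n_\sigma)$ along $\exp(sm)$ shows that the second derivative of the field induced by $n_\sigma$ is a non-zero multiple of $\langle\gamma,\sigma\rangle$.

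Normalize a null frame by $Z\in\ell$, $g(Z,T)=-1$, and $m\in\R Z+\R T$. We view $V$ as a subbundle of $\cS$ and split $\gamma=Y+\gamma'$ with $Y\in V$ and $\gamma'\perp V$. We have just seen that $Y\ne0$. Put
\[\Theta v=(\nabla_vm)_\cS,\qquad\beta=\Theta Z,\qquad p=|Y|^2,\qquad b=\langle\beta,Y\rangle.\]

\begin{proposition}\label{prop:integral}
We have $k=1$, and $\int pb=-\int p^2$ on $\Gamma\backslash\Omega$.
\end{proposition}
\begin{proof}
Let $\bar\nabla$ be the induced connection on $\cS$, and write $\nabla_ZZ=\alpha Z$, so that $\dv Z=\alpha$. Computing the $\cS$-components of the curvature from \eqref{eq:gamma} gives
\begin{align}
\bar\nabla_v\gamma&=\langle\gamma,v\rangle\gamma+(R(v,m)Z)_\cS&&(v\in\ell^\perp),\label{eq:R1}\\
\bar\nabla_v\beta&=\langle\beta,v\rangle\beta+(R(v,Z)m)_\cS+\bar\nabla_Z(\Theta v)+\alpha\,\Theta v&&(v\in\cS,\ \bar\nabla_Zv=0).\label{eq:R2}
\end{align}

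By Lemma~\ref{lem:tensor}, $(R(Z,m)Z)_\cS=0$, and the boost-invariant part of $R$ is fixed by $V$. So this part is fixed by $\mathrm{SO}^0(\R Z\oplus\R m\oplus V)$. Thus, there is a function $c$ with
\[(R(\sigma,m)Z)_\cS=(R(\sigma,Z)m)_\cS=c\,\sigma\qquad(\sigma\in V),\]
and $R(v,m)Z\perp V$ for $v\perp\ell\oplus V$.

Geodesics orthogonal to $\ell\oplus V$ are fixed by $V$, so $V$ is parallel along them. The tensor $(v,X)\mapsto\nabla_vX\bmod(\ell\oplus V)$, $X\in\ell\oplus V$, is invariant under $n_\sigma$. Evaluating this invariance at $(m,\sigma')$ gives
\[\bar\nabla_\sigma\sigma'\equiv\langle\sigma,\sigma'\rangle\gamma'\mod V.\]
The gradient of $p$ is fixed by $V$, so $p$ is constant along $\ell\oplus V$.

Now \eqref{eq:R1} gives $\bar\nabla_vY=\langle\gamma,v\rangle Y$ for $v\perp\ell\oplus V$. In particular, $dp=2p\langle\gamma',\cdot\rangle$ on $\ell^\perp$. It also gives $(\bar\nabla_\sigma Y)_V=\langle Y,\sigma\rangle Y+(c+|\gamma'|^2)\sigma$. From $Yp=0$ we obtain
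\[c+|\gamma'|^2=-p,\qquad\bar\nabla_\sigma Y=\langle Y,\sigma\rangle\gamma-p\,\sigma.\]
Therefore, $\dv Y=\operatorname{tr}_\cS\bar\nabla Y-\langle\beta+\gamma,Y\rangle=-kp-b$.

Put $a=\langle\Theta Y,Y\rangle$. Equation~\eqref{eq:R2} and $[Z,m]\equiv\beta-\gamma-\alpha m\pmod\ell$ yield
\[Yb=b^2+cp+p\langle\beta,\gamma'\rangle+\dv(aZ),\qquad\dv\big(dp(m)Z\big)=2p\langle\beta-\gamma,\gamma'\rangle.\]
Altogether,
\[\dv(pY)=-kp^2-pb,\qquad\dv(bY-aZ)-\tfrac12\dv\big(dp(m)Z\big)=-p^2-kpb.\]

The three vector fields have bounded divergence, because $\gamma$ and the leafwise derivatives of $m$ are bounded on $M$. The fields $pY$ and $bY-aZ$ are bounded and tangent to leaves, hence complete in $\Omega$. The third one grows at most linearly along the complete null geodesics, since its divergence is the derivative of its affine speed. So it is complete as well.

As the volume is finite, all three divergences integrate to zero on each component of $\Gamma\backslash\Omega$. Hence $\int pb=-k\int p^2$ and $(k^2-1)\int p^2=0$.
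\end{proof}

\subsection{Horocyclic manifolds}

\begin{proposition}\label{prop:horo}
In this situation, $\tM$ is a horocyclic model with $\ell=\R Z$. The group $\tG$ normalizes the left action of $S=\SL$ and the line of Killing fields $\R Z$. The flow of $Z$ preserves no $\Gamma$-invariant timelike line field.
\end{proposition}
\begin{proof}
We begin with the Lie algebra. Let $u(\cL)=0$, and choose $X\in V_x$ and $F\in\mf h$ inducing $u^2\partial_u$ and $\partial_u$. From now on, $Z$ denotes the Killing field $[X,[X,F]]-2X$. It is non-zero, so it spans $\mf q_\cL\cap\mf h_0$ because $k=1$. By the Jacobi identity,
\[[Z,F]=\big[X,[[X,F],F]-2F\big]\in[X,\mf h_0]\subseteq\R Z.\]
So $\R Z$ is an ideal of $\mf h$. Hence $Z$ spans $\ell$ on an open set, and then everywhere.

The kernel of the action of $\mf h$ on $\mf h_0/\R Z$ is an ideal containing $X$. So it contains a subalgebra $\mf s\cong\mf{sl}_2(\R)$ complementary to $\mf h_0$. By semisimplicity, $\mf s$ commutes with $\mf h_0$. It is thus the derived algebra of the centralizer of $\mf h_0$, and $\tG$ normalizes it.

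A non-trivial analytic action of $\mf s$ on an interval has no fixed points, so $\Omega=\tM$. Take $F\in\mf s$. The values of $F$, $[X,F]$, $[X,[X,F]]$ at $x$ show that $\mf s$ acts locally freely with Lorentzian orbits. They also show that $Z(x)$ is the value of a nilpotent element $e_x\in\mf s$.

Next, we show that $\mf s$ is complete. The Borel subalgebra $\mf b_x\ni e_x$ is tangent to the leaf through $x$, so it is complete along that leaf. Hence, the universal cover of the orbit of $x$ is the preimage in $S$ of an open interval of $S/\exp\mf b_x\cong\R$. By Lemma~\ref{lem:complete}, this interval is constant along leaves. If some interval has an endpoint, then on a non-empty invariant open set that endpoint is less than one full turn from the base point. It determines a Borel subalgebra different from $\mf b_x$, whose nilradical is transverse to $\ell^\perp$ at $x$. This contradicts Lemma~\ref{lem:transversal}. So $S$ acts on $\tM$.

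If $Z$ preserved a $\Gamma$-invariant timelike line field, we could take $T$ in it. Then $Z$ would preserve $\R m$, so $\beta=\gamma$ and $b=p$. This contradicts Proposition~\ref{prop:integral}.

The isometries commuting with $S$ preserve a Riemannian metric, built from a basis of $\mf s$ and from $g$ on the normal spaces of the orbits. So the flow of $Z$ is proper or has compact closure. A compact closure would be normalized by $\Gamma$, and averaging $T$ over it is excluded by the previous step.

The equivariant map $x\mapsto e_x$ lifts to a map $\tM\to S/\exp(\R e)$ for a fixed nilpotent $e$. On its fiber, $\exp(te)$ acts as the flow of $Z$. Since this flow is proper, the fiber is $\R\times N$, and $\tM=S\times N$. The metric is then of the form \eqref{eq:horo}.
\end{proof}

Give $N$ the quotient Riemannian metric, and let $B\subset S$ be the connected Borel subgroup containing $\exp(\R e)$. Up to finite index, the elements of $\tG$ have the form
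\[\delta(s,y)=\big(a_\delta\,s\,b_\delta(y)^{-1},\psi_\delta(y)\big),\qquad a_\delta\in S,\quad b_\delta:N\to B,\quad\psi_\delta\in\Isom(N).\]
Let $\chi(\delta)$ be the factor by which $\delta$ multiplies $Z$. The next argument resembles the computation of volumes of anti-de Sitter manifolds in \cite{Th18}.

\begin{lemma}\label{lem:bounded}
There is a divergent sequence in $\tG$ along which $(a_\delta,\psi_\delta)$ converges.
\end{lemma}
\begin{proof}
As $B$ is contractible, there is a map $\theta:\tM\to B$ with $\theta(\delta x)=b_\delta(y)\theta(x)$ for $\delta\in\Gamma$, unique up to equivariant homotopy. The map $\Phi=(s\theta,y):\tM\to S\times N$ is equivariant for $\delta\mapsto(a_\delta,\psi_\delta)$.

Let $Q$ be the quotient of $S\times N$ by the closure of the image of $\Gamma$. The formula
\[I(\varphi)=\int_M\Phi^*(\varphi\,\vol_S\wedge\vol_N)\]
defines a compactly supported signed measure on $Q$. By Stokes' theorem, it does not depend on $\theta$. So it is $G$-invariant.

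We have $\theta^*\vol_S=0$, and therefore
\[(s\theta)^*\vol_S=s^*\vol_S+\mathrm{const}\cdot d\,k(s^{-1}ds\wedge d\theta\,\theta^{-1}),\]
where $k$ is the Killing form. The product of the last two-form with $\vol_N$ is $\Gamma$-invariant. Hence $I(1)=\int_Ms^*\vol_S\wedge\vol_N\ne0$.

So the support of $I$ is a non-empty compact $G$-invariant subset of $Q$. Thus, every element of $G$ has a lift whose image lies in a fixed compact subset of $S\times\Isom(N)$.
\end{proof}

Let $(\delta_j)$ be such a sequence. If $\log\chi(\delta_j)$ is bounded, then $(\delta_j)$ is bounded modulo the flow of $Z$, since $a_{\delta_j}^{-1}\delta_j$ commutes with $S$.

In the unipotent case, take a generic point $x$ and $s_{ij}\in S$ with $s_{ij}\delta_i^{-1}\delta_jx\to x$ as $i,j\to\infty$. The group $I_x$ fixes $\pm Z(x)$. So \eqref{eq:return} shows $\chi(\delta_i^{-1}\delta_j)\to1$, and we obtain:

\begin{itemize}
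\item[(B)] Proposition~\ref{prop:horo} holds, and some divergent sequence is bounded modulo the flow $J$ of $Z$.
\end{itemize}

In the anti-de Sitter case, $k=1$ gives $d=2$. So $\mf e=\mf s\oplus\mf s'$ with $Z\in\mf s'\cong\mf{sl}_2(\R)$. The Borel subalgebra of $\mf s'$ containing $Z$ is tangent to the leaves, hence complete, and $\chi$ is non-trivial on it. We obtain:

\begin{itemize}
\item[(B$'$)] Proposition~\ref{prop:horo} holds, and some divergent sequence is bounded modulo the group $J$ generated by this Borel subalgebra.
\end{itemize}

\subsection{End of the proofs}\label{par:end}

We have shown that one of (A), (A$'$), (B), (B$'$) holds. Now let $G=\langle f\rangle$.

\begin{lemma}
\textnormal{(A$'$)} implies \textnormal{(A)}, and \textnormal{(B$'$)} implies \textnormal{(B)}.
\end{lemma}
\begin{proof}
It suffices to show that $\log\chi$ is bounded on every sequence $(\delta_j)$ in $\tG$ that is bounded modulo $J$.

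The null lines other than $\R Z$ in $\mf t$ or $\mf s'$, respectively, form a Euclidean space. The group $\tG$ acts on it by similarities of ratio $\chi$. It has no fixed point, by Lemma~\ref{lem:transversal}.

Suppose that $\log\chi(\delta_j)$ is unbounded, and take $\delta=(\delta_1^{-1}\delta_j)^{\pm1}\in\Delta$ with large $\chi(\delta)$. If $\Delta$ acted commutatively on the Euclidean space, the fixed point of $\delta$ would be fixed by $\tG$. So the algebra $\mf u$ of Lemma~\ref{lem:hull} contains an element acting as a non-zero translation. Therefore, $\mf u$ meets non-trivially the sum $\mf a$ of the generalized eigenspaces of $\Ad\delta$ for the eigenvalues of size comparable to $\chi(\delta)$. Since $\delta$ is bounded modulo $J$, the space $\mf a$ lies in the Lie algebra of $J$.

In case (A$'$), $\mf a=\R Z\oplus V_x$ for $x$ in the $\delta$-invariant hyperplane of $\R^{1,d}$ parallel to $Z^\perp$, and $\mf u\cap\mf a\not\subseteq\R Z$. An element of $\mf a\setminus\R Z$ is a null rotation at some point. This is impossible, since $\cU$ acts properly.

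In case (B$'$), $\mf a=\R Z$. The proper action of $\Gamma\cU$ preserves a timelike line field, which contradicts Proposition~\ref{prop:horo}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:par}]
We apply Lemma~\ref{lem:nil}. After passing to a power, $f$ has a lift $\delta\in\Delta\subset\cN'$. The group $\Gamma\cN$ acts properly on $\tM$.

In case (A), we get $\cN'x=\cN x$ for almost every $x$ in an open set. By analyticity, this holds for all $\cN$-orbits of maximal dimension. By density and properness, it holds everywhere. This is alternative~(ii).

In case (B), $\cN'=\cN\exp(\R Z)$. Since $\tG/\Gamma$ is abelian, $\tG$ acts trivially on $\cN'/\cN$. So it fixes $Z$, and the flow $\phi^t$ of $Z$ descends to $M$. Write $\delta=\phi^t\nu$ with $\nu\in\cN$. Then $\nu$ normalizes $\Gamma$, commutes with $\phi^t$, and preserves a $\Gamma\cN$-invariant Riemannian metric. So it induces an equicontinuous isometry of $M$. This is alternative~(i).
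\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
Suppose that $G=\Isom(M)$ is non-compact and all its elements are equicontinuous. Then $G^0$ is compact.

For $n\ge3$, \cite[Theorem~A]{Fr21} states the following. If a closed compactly generated subgroup of $G$ has exponential growth, then $G$ is virtually a compact extension of $\mathrm{PSL}_2(\R)$ or of a Kleinian group. In either case, $G$ would contain an element with unbounded powers. Hence $G$ is amenable, and it is polarized by Theorem~\ref{th:zeghib}. For $n=2$, this follows from \cite[Theorem~2.4]{Ze99a}, since $G$ preserves the pair of null foliations.

Replace $G$ by the centralizer of the semisimple part of $G^0$. This subgroup is cocompact and has abelian identity component. In each of the cases (A), (A$'$), (B), (B$'$), a divergent sequence is bounded modulo a connected solvable group $J$ normalized by $\tG$. So $L=(\overline{\tG J})^0$ is solvable, and $\Delta=\tG\cap L$ has unbounded image in $G$.

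As $\Delta$ is closed in a connected solvable Lie group, $\Delta/\Delta^0$ is polycyclic \cite[Chapter~III]{Ra72}. So $\Delta$ is a finite product of $\Delta^0$ and cyclic subgroups, each of which has bounded image in $G$. This is a contradiction, and the corollary follows from Theorem~\ref{th:main}.
\end{proof}

\end{document}
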